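\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\flow}{\mathsf{g}}
\DeclareMathOperator{\tr}{tr}

\title[The prime geodesic theorem in higher dimensions]{The classical exponent in the prime geodesic theorem is not optimal in dimension four or more}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the error term in the prime geodesic theorem is $O(x^{n-5/3+4/\sqrt n})$ for every closed hyperbolic manifold of dimension $n\geq 4$. The classical exponent is $n-3/2+1/(2n)$, so the gain tends to $1/6$ as the dimension grows. We also show that the classical exponent can be lowered in each dimension $n\geq 4$, by an amount that depends only on $n$. Neither result assumes arithmeticity. Examples show that no exponent below $n-2$ is possible.
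\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, hyperbolic manifold of dimension $n=m+1$ and let $\calC(M)$ be its set of oriented closed geodesics. For $\gamma\in\calC(M)$, write $\ell(\gamma)$ for its length and $\Lambda(\gamma)$ for the length of the underlying primitive geodesic. Write the eigenvalues of the Laplacian in $[0,m^2/4)$ as $\alpha_j(m-\alpha_j)$ with $m=\alpha_0>\alpha_1\geq\dots>m/2$. The error term in the prime geodesic theorem is
\[
E_M(x)=\sum_{\ell(\gamma)\leq\log x}\Lambda(\gamma)-\sum_j\frac{x^{\alpha_j}}{\alpha_j}.
\]
This paper bounds $E_M$ in dimensions $n\geq4$, using sign conditions in the Selberg trace formula together with moment estimates for oscillatory sums.

The known bound goes back to Huber and Selberg for surfaces, and to Gangolli \cite{Gan}, DeGeorge \cite{DeG} and Sarnak \cite{Sar} in higher dimensions. It reads
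\begin{equation}\label{eq:classical}
E_M(x)=O(x^{\theta_n}),\qquad\text{where}\quad\theta_n=m-\frac{m}{2n}=n-\frac32+\frac1{2n}.
\end{equation}
Thus $\theta_2=3/4$ and $\theta_3=5/3$. This is what the trace formula gives when each eigenvalue is estimated in absolute value, and it is a long-standing problem to find cancellation between the eigenvalues.

The published improvements concern arithmetic groups in dimensions $2$ and $3$. For the modular surface, see Iwaniec \cite{Iwa}, Luo and Sarnak \cite{LS}, Soundararajan and Young \cite{SY}, and most recently Acosta Reche \cite{AR}. For the Picard group, the exponent $13/8+\eps$ was obtained in \cite{BCCFL}, and Li and Qi \cite{LQ} have reached $36/23+\eps$ for Bianchi manifolds. These works rely on Kloosterman sums and $L$-functions. As far as we know, \eqref{eq:classical} has not been improved by a power of $x$ for any manifold of dimension at least $4$. (The exponent $3(n-1)/4$ stated in \cite{Park} was later corrected \cite{Avd}. Proposition \ref{prop:lower} below shows that it fails for $n\geq6$.)

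The bound \eqref{eq:classical} always saves less than $x^{1/2}$ over the main term $x^{n-1}$. Our main result saves almost $x^{2/3}$ in large dimensions.

\begin{thm}\label{thm:large}
If $M$ is a closed hyperbolic manifold of dimension $n\geq4$, then
\[
E_M(x)=O\left(x^{\,n-\frac53+\frac4{\sqrt n}}\right).
\]
\end{thm}

This is stronger than \eqref{eq:classical} for all $n\geq576$. A second argument gives a smaller gain, but it reaches down to dimension $4$.

\begin{thm}\label{thm:all}
For every $n\geq4$, there is a $\delta_n>0$ such that every closed hyperbolic $n$-manifold $M$ satisfies $E_M(x)=O(x^{\theta_n-\delta_n})$.
\end{thm}

We do not compute $\delta_n$. By looking at the jumps of $E_M$, both theorems also bound the multiplicity of $\log x$ in the length spectrum. In the opposite direction, the familiar discreteness of arithmetic traces gives the following.

\begin{prop}\label{prop:lower}
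In every dimension $n\geq4$, there is a closed hyperbolic manifold $M$ for which $E_M(x)$ is not $o(x^{n-2})$.
\end{prop}

The best exponent valid for all closed $n$-manifolds therefore lies between $n-2$ and $n-5/3+o(1)$. We do not determine it.

Our use of sign conditions resembles the method by which Fortier Bourque and Petri bound the multiplicity of $\lambda_1$ on hyperbolic surfaces \cite[Lemmas 3.2 and 5.9]{FBP}, adapted from Cohn and Elkies \cite{CE}. They trap the number of eigenvalues in an interval by using test functions of prescribed sign in the trace formula. They treat lengths in intervals of fixed size in a similar way in \cite{FBPkiss}. We apply majorants and minorants to lengths at a scale finer than the spectral side can resolve. The test functions then have high frequencies, which we estimate on the geometric side.

To do so, we cut each closed geodesic into a short arc and a long arc. We raise the sum over short arcs to an even power, and use positivity a second time to replace the sum over long arcs by an integral. This use of H\"older's inequality is in the tradition of Vinogradov and Burgess (see \cite{IK}). Group elements are cut into blocks for similar purposes in \cite{BK} and \cite{BD}. The new input is that the two arcs meet at \emph{two} points. The length is then nearly the logarithm of a product of two linear forms, and the curvature of this product gives cancellation. Theorem \ref{thm:large} uses a moment of order about $n$, while Theorem \ref{thm:all} uses the fourth moment.

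Throughout, $x=e^L$ is large and
\[
T_0=x^{m/(2n)},\qquad\text{so that}\quad x^{\theta_n}=x^m/T_0=x^{m/2}T_0^m=T_0^{2m+1}.
\]
Constants implied by $\lesssim$ and $O$ may depend on $M$ and on bounds for finitely many derivatives or Schwartz seminorms of the auxiliary functions. Exponents denoted by $c$ or $C$, and constants in expressions $O(\eps)$, depend only on $n$. A quantity is \emph{negligible} if it decays faster than every power of $x$.

\section{Linear programming bounds for the length spectrum}

In this section, we reduce both theorems to estimates for oscillating sums over closed geodesics.

\subsection{The trace formula}

Let $f$ be smooth, even and compactly supported, and let $\widehat f(r)=\int f(u)e^{-iru}\,du$. Writing the eigenvalues of $M$ as $m^2/4+r_i^2$, we have
\begin{equation}\label{eq:STF}
\sum_i\widehat f(r_i)=\mathrm{vol}(M)\int_0^\infty\widehat f(r)\,\mathrm{Pl}_n(r)\,dr+\sum_{\gamma\in\calC(M)}\frac{\Lambda(\gamma)f(\ell(\gamma))}{e^{m\ell(\gamma)/2}D(\gamma)},
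\end{equation}
where $\mathrm{Pl}_n(r)\lesssim(1+r)^m$ is the Plancherel density and $D(\gamma)=1+O(e^{-\ell(\gamma)})$ \cite[Section 3]{FBPkiss}. We also use Weyl's bound $\#\{i:|r_i|\leq R\}\lesssim R^n$ for $R\geq1$, and the bound $\sum_{\ell(\gamma)\leq L}\Lambda(\gamma)\lesssim x^m$.

\begin{lem}\label{lem:smooth}
Let $T\geq1$ and let $F$ be smooth and supported in $(-\infty,1]$, with $\|F\|_\infty\lesssim1$ and $\|F^{(i)}\|_1\lesssim T^{i-1}$ for $1\leq i\leq n+1$. Then
\[
\sum_\gamma\Lambda(\gamma)F(\ell(\gamma)-L)=\sum_jx^{\alpha_j}\int F(u)e^{\alpha_ju}\,du+O(x^{m/2}T^m+x^{m-1}).
\]
\end{lem}

\begin{proof}
Apply \eqref{eq:STF} to $f(u)=F(|u|-L)e^{m|u|/2}$, multiplied by a fixed even cutoff that vanishes near $0$ and equals $1$ outside $[-1,1]$. The cutoff changes both sums in the statement by $O(1)$. Replacing $D(\gamma)$ by $1$ costs $O(x^{m-1})$. The imaginary $r_i$ give the stated main terms up to $O(x^{m/2})$. For real $r$, integration by parts gives
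\[
|\widehat f(r)|\lesssim x^{m/2}\min\left(1,|r|^{-1},T^n|r|^{-n-1}\right),
\]
so the real $r_i$ and the integral term contribute $O(x^{m/2}T^m)$.
\end{proof}

A majorant and a minorant of $1_{(-\infty,0]}$ at scale $1/T_0$ give \eqref{eq:classical}. Taking instead non-negative bumps of width $1/\min(T,T_0)$ and summing over their translates, we obtain
\begin{equation}\label{eq:window}
\sum_{|\ell(\gamma)-L|\leq1}\frac{\Lambda(\gamma)}{(1+T|\ell(\gamma)-L|)^2}\lesssim\frac{x^m}{\min(T,T_0)}\qquad(T\geq1).
\end{equation}

\subsection{Majorants and minorants}

A \emph{band function} is a Schwartz function $\psi$ such that $\widehat\psi$ is supported in $\{1/2\leq|t|\leq2\}$. For such a function, put
\[
S_\psi(T)=\sum_{|\ell(\gamma)-L|\leq1}\Lambda(\gamma)\,\psi\big(T(\ell(\gamma)-L)\big).
\]

\begin{lem}\label{lem:LP}
Let $x^{1/10}\leq T_-\leq T_+\leq x$ be powers of $2$. Suppose that $|S_\psi(T)|\lesssim\mathcal E$ for all $T\in[T_-,T_+]$, uniformly over bounded families of band functions. Then
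\[
|E_M(x)|\lesssim x^{m/2}T_-^m+\mathcal E\log x+x^m/T_+.
\]
\end{lem}

\begin{proof}
We use majorants and minorants of Beurling--Selberg type. Choose a real even Schwartz function $\varphi$ with $\widehat\varphi=1$ on $[-\frac12,\frac12]$ and $\widehat\varphi=0$ outside $[-1,1]$, and put $\varphi_T(u)=T\varphi(Tu)$. Let $I=1_{(-\infty,0]}$. Choose a Schwartz function $\omega_0\geq1_{[0,1]}$ with $\widehat{\omega_0}$ supported in $[-1,1]$, and set
\[
\omega(u)=\sum_{j\in\ZZ}\omega_0(u-j)\sup_{[j,j+1]}|I*\varphi-I|,\qquad F^\pm(u)=(I*\varphi\pm\omega)(T_+u).
\]
The function $\omega$ is Schwartz because $I*\varphi-I$ decays rapidly. Let $\chi:\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Then $\chi F^-\leq I\leq\chi F^+$. Since $\Lambda\geq0$, the counting function lies between the two sums $\sum\Lambda(\gamma)(\chi F^\pm)(\ell(\gamma)-L)$. The main terms that Lemma \ref{lem:smooth} attaches to $\chi F^\pm$ equal $\sum x^{\alpha_j}/\alpha_j+O(x^m/T_+)$.

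The Fourier transform of $F^\pm$ is supported in $[-T_+,T_+]$, so
\[
F^\pm=F^\pm*\varphi_{T_-}+\sum_TF^\pm*(\varphi_{2T}-\varphi_T),
\]
where $T$ runs over the powers of $2$ in $[T_-,T_+]$. Lemma \ref{lem:smooth} applies to $\chi\cdot(F^\pm*\varphi_{T_-})$ with parameter $T_-$. Each other summand equals $\psi(Tu)$ for a band function $\psi$ in a bounded family. After multiplication by $\chi$, its geometric sum is $S_\psi(T)$ up to a negligible error. Its main terms are negligible, since $\chi(u)e^{\alpha_ju}$ is Schwartz and $\widehat\psi$ vanishes near $0$.
\end{proof}

\section{Cutting closed geodesics in two}

We now write $S_\psi(T)$ as a sum over pairs of arcs.

\subsection{Blocks}

Equip $\RR^{n+1}=\RR e_0\oplus\RR^m\oplus\RR e_\infty$ with the Lorentzian form $\langle z,z\rangle=2z_0z_\infty-2|z'|^2$. Let $G=\mathrm{Isom}(\HH^n)$ be the group of linear isometries that preserve the future cone, and write $M=\Gamma\backslash\HH^n$. For $p,q\in\RR^m$, consider the null vectors
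\[
v(p)=e_0+p+|p|^2e_\infty\qquad\text{and}\qquad w(q)=e_\infty+q+|q|^2e_0.
\]
Let $\nn^+_p\in G$ be the unipotent element that fixes $e_\infty$ and sends $e_0$ to $v(p)$. Let $\nn^-_q$ be the one that fixes $e_0$ and sends $e_\infty$ to $w(q)$. Let $d_s$ multiply $e_0$ by $e^{-s}$ and $e_\infty$ by $e^s$, and fix $\RR^m$. Then $d_s\nn_p^\pm d_{-s}=\nn^\pm_{e^{\pm s}p}$.

We write $w\otimes v$ for the map $z\mapsto\langle z,v\rangle w$, and set $\Pi=e_\infty\otimes e_0$. Every $g\in G$ with $\langle ge_\infty,e_0\rangle\neq0$ has a unique expression $g=\nn^-_qd_s\kappa\,\nn^+_{-p}$ with $\kappa\in \mathrm O(m)$. Its coordinates $(p,q,s)=(p_g,q_g,s_g)$ are determined by
\begin{equation}\label{eq:coords}
ge_\infty=e^sw(q)\qquad\text{and}\qquad g^{-1}e_0=e^sv(p).
\end{equation}
If $p$ and $q$ are bounded and $s\geq0$, then
\begin{equation}\label{eq:rankone}
g=e^s\,w(q)\otimes v(p)+O(1).
\end{equation}

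Fix a small $\eps>0$ depending only on $n$. For large $l$, let $\calB_\eps(l)$ be the set of $g$ with $|p_g|,|q_g|,|s_g-l|\leq\eps$. For such $g$, the matrix $e^{-l}g$ is within $O(\eps)$ of $\Pi$. Conversely, \eqref{eq:coords} shows that $g\in\calB_\eps(l)$ whenever $e^{-l}g$ is close enough to $\Pi$. A \emph{block of length $l$} is a subset of $h^{-1}\Gamma h'\cap\calB_\eps(l)$ for some $h,h'\in G$.

\begin{lem}\label{lem:spacing}
Let $P$ be a block of length $l=l'+l''$, where $l',l''\geq0$. Only $O(1)$ elements $g\in P$ have $q_g$ in a given ball of radius $e^{-l'}$ and $p_g$ in a given ball of radius $e^{-l''}$. In particular, $|P|\lesssim e^{ml}$. The same holds with any fixed constant in place of $\eps$.
\end{lem}

\begin{proof}
If $q_0$ and $p_0$ are the centers, then these elements lie in $\nn^-_{q_0}d_{l'}Kd_{l''}\nn^+_{-p_0}$ for a fixed compact set $K\subset G$. As $\Gamma$ is discrete and cocompact, $|\Gamma\cap g_1Kg_2|$ is bounded uniformly in $g_1,g_2\in G$.
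\end{proof}

\subsection{Unfolding}

A \emph{wave sum of length $l$} is a function on $\RR^{n+1}\times\RR^{n+1}$ of the form
\[
X(v,w)=\sum_{a\in P}c_a(v,w)\,\psi\big(T\log\langle e^{-l}aw,v\rangle\big).
\]
Here $P$ is a block of length $l$ and $\psi$ is a band function. The $c_a$ are smooth, supported within $O(\eps)$ of $(e_0,e_\infty)$, and uniformly bounded in every $C^j$ norm.

\begin{lem}\label{lem:cut}
Let $L=l_1+l_2$ with $l_1$ and $l_2$ large, and let $x^{1/10}\leq T\leq e^{l_2}$. Up to an error $O(x^me^{-l_2}\max(1,T/T_0))$, the sum $S_\psi(T)$ is a sum of $O(1)$ terms
\[
\sum_{b\in P_2}X\big(v(p_b),e^{s_b-l_2}w(q_b)\big),
\]
where $X$ is a wave sum of length $l_1$ and $P_2$ is a block of length $l_2$.
\end{lem}

\begin{proof}
Identify the unit tangent bundle $G/\mathrm O(m)$ of $\HH^n$ with the set of pairs $(v,w)$ of future null vectors such that $\langle v,w\rangle=1$. The base point is $o=(e_0,e_\infty)$ and the geodesic flow is $\flow_t(v,w)=(e^{-t}v,e^tw)$. Choose a finite set $\calH\subset G$ and smooth functions $\chi_h\geq0$, supported very close to $o$, such that
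\[
\sum_{h\in\calH}\sum_{\gamma\in\Gamma}\chi_h(h^{-1}\gamma^{-1}\zeta)=1\qquad\text{for all }\zeta.
\]

For loxodromic $g$, let $\zeta_g$ be a unit vector along its oriented axis. The centralizer of a non-trivial $\gamma\in\Gamma$ is cyclic, and its generator has translation length $\Lambda(\gamma)$. So for bounded $F$ with compact support,
\[
\sum_{\gamma\in\calC(M)}\Lambda(\gamma)F(\ell(\gamma))=\sum_h\sum_{\gamma\in\Gamma\setminus\{1\}}F(\ell(\gamma))\int_\RR\chi_h(h^{-1}\flow_t\zeta_\gamma)\,dt.
\]
Insert the partition of unity again at $\flow_{t+l_1}\zeta_\gamma$, with indices $h'$ and $\gamma'$. In the variables $a=h^{-1}\gamma'h'$ and $b=h'^{-1}\gamma'^{-1}\gamma h$, the right-hand side becomes
\begin{equation}\label{eq:unfold}
\sum_{h,h'}\sum_{ab\neq1}W(a,b)F(\ell(ab)),\qquad W(a,b)=\int_\RR\chi_h(\flow_t\zeta_{ab})\,\chi_{h'}(a^{-1}\flow_{t+l_1}\zeta_{ab})\,dt,
\end{equation}
where $a\in h^{-1}\Gamma h'$ and $b\in h'^{-1}\Gamma h$.

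If $W(a,b)\neq0$, then $a\in ud_{l_1}\mathrm O(m)u'^{-1}$ and $b\in u'd_{\ell(ab)-l_1}\mathrm O(m)u^{-1}$ with $u,u'$ close to the identity. If also $|\ell(ab)-L|\leq T^{-1/2}$, then $a$ and $b$ lie in the blocks $P_1=h^{-1}\Gamma h'\cap\calB_\eps(l_1)$ and $P_2=h'^{-1}\Gamma h\cap\calB_\eps(l_2)$. Terms with $|\ell-L|>T^{-1/2}$ are negligible by the decay of $\psi$. Hence, up to a negligible error,
\begin{equation}\label{eq:pairs}
S_\psi(T)=\sum_{h,h'}\sum_{a\in P_1}\sum_{b\in P_2}W(a,b)\,\psi\big(T(\ell(ab)-L)\big).
\end{equation}

Put $A=e^{-l_1}a$ and $B=e^{-l_2}b$. Then $e^{\ell(ab)-L}$ is the simple eigenvalue of $AB$ near $1$. We may take $\zeta_{ab}=(v,w)$, where $w$ and $v$ are the corresponding eigenvectors of $AB$ and of its adjoint $(AB)^*$, normalized by $\langle w,e_0\rangle=\langle v,w\rangle=1$. Moreover,
\[
a^{-1}\flow_{l_1}\zeta_{ab}=(A^*v,\,e^{L-\ell(ab)}Bw).
\]
Extend each $\chi_h$ smoothly to $\RR^{n+1}\times\RR^{n+1}$, keeping its support near $o$. The formulas above then express $W$ and $\ell(ab)-L$ as smooth functions of the matrices $(A,B)$ near $(\Pi,\Pi)$. These functions do not depend on $l_1$ or $l_2$.

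By \eqref{eq:rankone}, $B$ is within $O(e^{-l_2})$ of $e^{s_b-l_2}w(q_b)\otimes v(p_b)$. The non-zero eigenvalue of $A(w\otimes v)$ is $\langle Aw,v\rangle$. So replacing $B$ by this rank one matrix puts \eqref{eq:pairs} in the required form, at a cost of
\[
O\Big(Te^{-l_2}\sum_{a,b}(1+T|\ell(ab)-L|)^{-2}\Big).
\]
To bound this sum, repeat the unfolding with each $\chi_h$ replaced by a cutoff equal to $1$ on a fixed large neighborhood of $o$. The new cutoffs have bounded sums over $\Gamma$, and the new weight is $\gtrsim1$ on $P_1\times P_2$. Thus $\sum_{P_1\times P_2}F(\ell(ab))\lesssim\sum\Lambda(\gamma)F(\ell(\gamma))$ for all $F\geq0$, and \eqref{eq:window} finishes the proof.
\end{proof}

We pass from values of $X$ to integrals with Sobolev's inequality. If $Q\subset\RR^D$ is a cube of side comparable to $1/T$ and $k\geq1$, then
\begin{equation}\label{eq:sobolev}
\sup_Q|X|^k\lesssim T^D\sum_{|\nu|\leq D}\int_Q|T^{-|\nu|}\partial^\nu X|^k.
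\end{equation}
Derivatives of band functions are band functions, so each $T^{-|\nu|}\partial^\nu X$ is a sum of $O(1)$ wave sums. Our integral estimates for $X$ therefore apply to every term on the right.

\section{Large dimensions}

In this section, we prove Theorem \ref{thm:large}. For $n\leq500$ it follows from \eqref{eq:classical}, so assume that $n>500$. Let $k$ be the even element of $\{m-1,m\}$, and put
\[
\eta=\frac1{3\sqrt k}\qquad\text{and}\qquad\sigma=T^{-\eta}.
\]
The theorem rests on one moment estimate.

\begin{prop}\label{prop:high}
Let $X$ be a wave sum of length $l$, where $e^l=K\sigma^{-2}$ for a sufficiently large constant $K$. Then
\[
\|X\|_{L^k(\RR^{2n+2})}\lesssim e^{ml}\,T^{-\frac32+9\eta+\frac1{k\eta}}.
\]
\end{prop}

We first explain how the theorem follows.

\begin{proof}[Proof of Theorem \ref{thm:large}]
Choose powers of two $T_-\asymp x^{1/2-1/m}$ and $T_+\asymp x^{2/3-4/\sqrt n}$, and let $T\in[T_-,T_+]$. Apply Lemma \ref{lem:cut} with $e^{l_1}=K\sigma^{-2}$, so that $e^{l_2}\asymp xT^{-2\eta}$. Since $\eta>4/m$, we have $T\leq e^{l_2}\leq T^2$. By Lemma \ref{lem:spacing}, a cube of side $1/T$ in $\RR^{2n+2}$ contains $O(1)$ of the points $z_b=(v(p_b),e^{s_b-l_2}w(q_b))$. H\"older's inequality, \eqref{eq:sobolev} and Proposition \ref{prop:high} give
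\[
\sum_{b\in P_2}|X(z_b)|\lesssim e^{ml_2(1-1/k)}\,T^{(2n+2)/k}\,e^{ml_1}\,T^{-\frac32+9\eta+\frac1{k\eta}}\lesssim x^{m-1}\,T^{\frac12+\frac6k+11\eta+\frac1{k\eta}},
\]
where we used $n-2\leq k\leq m$. For $n>500$,
\[
\frac6k+11\eta+\frac1{k\eta}=\frac6k+\frac{20}{3\sqrt k}\leq\frac7{\sqrt n}.
\]
The error in Lemma \ref{lem:cut} is $O(x^{m-1}T^{2\eta+1/2})$, because $T_0\geq x^{1/3}\geq T^{1/2}$. Therefore
\[
|S_\psi(T)|\lesssim x^{m-1}T_+^{\frac12+\frac7{\sqrt n}}\lesssim x^{m-\frac23+\frac8{3\sqrt n}}.
\]
Finally, $x^{m/2}T_-^m\asymp x^{m-1}$ and $x^m/T_+\asymp x^{n-5/3+4/\sqrt n}$. Lemma \ref{lem:LP} gives the result.
\end{proof}

\subsection{An oscillatory integral}

We need a standard estimate with explicit dependence on the Hessian.

\begin{lem}\label{lem:osc}
Let $\Phi$ be real-valued and let $c$ have support in a fixed ball of $\RR^D$. Suppose that both are bounded in every $C^j$ norm near the support of $c$. If the Hessian of $\Phi$ has at least $R$ singular values $\geq\rho$ at each point of that support, where $0<\rho\leq1$, then
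\[
\Big|\int c\,e^{iT\Phi}\Big|\lesssim(T\rho^3)^{-R/2}.
\]
\end{lem}

\begin{proof}
Use a partition of unity by $O(\rho^{-D})$ balls whose radius is a small multiple of $\rho$. In each ball, choose a point in the support of $c$, and slice parallel to the span of $R$ eigenvectors with eigenvalues of modulus $\geq\rho$ at that point. On a slice, the function $z\mapsto\Phi(z+y)-\Phi(z)$ has gradient of norm at least $\rho|y|/2$, and all its derivatives are $O(|y|)$. Expanding the square and integrating by parts in $z$, we see that the integral $I$ over a slice satisfies
\[
|I|^2\lesssim\rho^R\int_{\RR^R}(1+T\rho^2|y|)^{-R-1}\,dy\lesssim\rho^{2R}(T\rho^3)^{-R}.
\]
Each ball thus contributes $O(\rho^D(T\rho^3)^{-R/2})$.
\end{proof}

\subsection{The moment estimate}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Put $N=e^{ml}$. Expand $|X|^k$ and apply Fourier inversion to each factor $\psi$ or $\overline\psi$. This writes $\int|X|^k$ as a sum, over $\mathbf a=(a_1,\dots,a_k)\in P^k$, of integrals
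\[
I(\mathbf a)=\int c(v,w,t)\,e^{iT\Phi}\,dv\,dw\,dt,\qquad\Phi=\sum_{i=1}^kt_i\log\langle e^{-l}a_iw,v\rangle,
\]
with $1/2\leq|t_i|\leq2$ on the support of $c$.

Let $v_i=v(p_{a_i})$ and $w_i=w(q_{a_i})$. Consider the two $k\times(n+1)$ matrices with rows $v_i$ and with rows $w_i$. For each one, count how many of its $k$ singular values are less than $\sigma$. Call the larger count the \emph{defect} $j$ of $\mathbf a$.

We first bound $I(\mathbf a)$ in terms of $j$. By \eqref{eq:rankone},
\[
\log\langle e^{-l}a_iw,v\rangle=s_{a_i}-l+\log\langle w_i,v\rangle+\log\langle v_i,w\rangle+O(e^{-l}),
\]
and the error bound holds for all derivatives. The two pairings on the right are close to $1$. For a tangent vector $(\dot v,\dot w,\dot t)$, put $y_i=\langle w_i,\dot v\rangle/\langle w_i,v\rangle$ and $z_i=\langle v_i,\dot w\rangle/\langle v_i,w\rangle$. Up to $O(e^{-l})$, the Hessian of $\Phi$ is the quadratic form
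\[
\sum_{i=1}^k\big(2\dot t_i(y_i+z_i)-t_iy_i^2-t_iz_i^2\big).
\]
The $i$-th summand has determinant $2t_i$ in the variables $(y_i,z_i,\dot t_i)$. So the form has matrix $\calL^{\top}\calQ\calL$, where $\calQ$ is a $3k\times3k$ matrix with bounded inverse and $\calL(\dot v,\dot w,\dot t)=(y,z,\dot t)$.

The map $\calL$ has at least $3k-2j$ singular values $\gtrsim\sigma$. Hence there are subspaces $V_1$ and $V_2$ of dimension $3k-2j$ on which $\calL$ and $\calL^\top$, respectively, are bounded below by a multiple of $\sigma$. The subspace $V_1\cap(\calQ\calL)^{-1}(V_2)$ has dimension at least $3k-4j$, and $\calL^\top\calQ\calL$ is bounded below on it by a multiple of $\sigma^2$. If $K$ is large, the error $O(e^{-l})$ does not affect this. Lemma \ref{lem:osc} gives
\begin{equation}\label{eq:Ia}
|I(\mathbf a)|\lesssim(T\sigma^6)^{-(3k-4j)/2}\leq T^{-\frac{3k}2+9k\eta+2j}.
\end{equation}
When $3k\leq4j$ this bound is trivial, since $T\sigma^6\geq1$.

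Next we count the tuples of defect $j$. Suppose, say, that the matrix with rows $v_i$ has $j$ singular values below $\sigma$. Then $|\sum\lambda_iv_i|\leq\sigma|\lambda|$ for all $\lambda$ in a $j$-dimensional subspace of $\RR^k$. Such a subspace is the graph of a linear map of bounded norm over some $j$ of the coordinates. Each of the $j$ corresponding rows is therefore within $O(\sigma)$ of the span of the other $k-j$ rows. Fix those other rows and project to $\RR^m$. Each of the $j$ points $p_{a_i}$ lies within $O(\sigma)$ of a fixed subspace of dimension at most $k-j\leq m-j$. Since $\sigma\geq e^{-l}$, Lemma \ref{lem:spacing} with $l'=0$ leaves $O(N\sigma^j)$ choices for each such $a_i$. The case of the rows $w_i$ is symmetric. So there are $O(N^k\sigma^{j^2})$ tuples of defect $j$.

Combining this with \eqref{eq:Ia} and the inequality $2j-\eta j^2\leq1/\eta$, we get
\[
\int|X|^k\lesssim N^kT^{-\frac{3k}2+9k\eta+\frac1\eta}.\qedhere
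\]
\end{proof}

\section{All dimensions from four on}

We turn to Theorem \ref{thm:all}, so now $m\geq3$. In the previous section we let $v$ and $w$ leave the light cone, which costs a fixed power of $T$. We can no longer afford this. From now on, we restrict wave sums to $v=v(p)$ and $w=e^sw(q)$. With $y=(p,q)\in\RR^{2m}$, they take the form
\[
X(y,s)=\sum_{a\in P}c_a(y,s)\,\psi\big(T(\phi_a(y)+s)\big),\qquad\phi_a(y)=\log\langle e^{-l}a\,w(q),v(p)\rangle.
\]
We need one proposition for the short arcs and one for the long arcs.

\begin{prop}\label{prop:short}
There is an $\eta_0=\eta_0(n)\in(0,1/2)$ with the following property. If $\mu=T^{\eta_0}$ and $X$ is a wave sum of length $l$ with $e^{ml}=\mu T$, then
\[
\int|X|^2\lesssim\mu\qquad\text{and}\qquad\int_A|X|\lesssim\mu^{1/2}|A|^{3/4}+\mu^{-1/2}
\]
for every measurable set $A\subset\RR^{2m+1}$.
\end{prop}

\begin{prop}\label{prop:long}
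Let $P$ be a block of length $l$, where $e^{ml}=T^{2m}N'$ with $N'$ large. Tile $\RR^{2m+1}$ by a grid of cubes $Q$ of side $\eps/T$, and let $Z(Q)$ be the number of $b\in P$ with $(p_b,q_b,s_b-l)\in Q$. There is a constant $Z_0$ such that
\[
\sum_{Z(Q)>Z_0}Z(Q)^2\lesssim T^{2m-1}N'^2.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\eta>0$ be small compared to $\eta_0/n$. Choose powers of two $T_\pm\asymp T_0^{1\pm\eta}$, let $T\in[T_-,T_+]$, and put $R=(T_0/T)^{2n}$. Apply Lemma \ref{lem:cut} with $e^{ml_1}=\mu T$. Then $e^{ml_2}=T^{2m}N'$ with $N'=RT/\mu$. In particular $e^{l_2}\geq T^2$, so the error in that lemma is $O(x^{\theta_n}T_0^{-1/2})$.

It remains to bound $\sum_QZ(Q)\sup_Q|X|$. The cubes with $1\leq Z(Q)\leq Z_0$ have total volume $O(N'/T)=O(R/\mu)$. For these we use \eqref{eq:sobolev} and the second bound of Proposition \ref{prop:short}. For the other cubes we use the Cauchy--Schwarz inequality, \eqref{eq:sobolev}, the first bound of Proposition \ref{prop:short}, and Proposition \ref{prop:long}. The result is
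\[
\sum_QZ(Q)\sup_Q|X|\lesssim T^{2m+1}\big(R^{3/4}\mu^{-1/4}+\mu^{-1/2}+R\mu^{-1/2}\big)\lesssim x^{\theta_n}T_0^{-\eta_0/8}.
\]
Since $x^{m/2}T_-^m+x^m/T_+\lesssim x^{\theta_n}T_0^{-\eta}$, Lemma \ref{lem:LP} gives the theorem, with a saving that depends only on $n$.
\end{proof}

\subsection{Distribution of short arcs}

The next lemma follows Margulis's method of counting by mixing \cite{Mar}. To keep the exponent independent of $M$, we use a theorem of Tsujii \cite[Theorem 1.1 and Corollary 1.2]{Tsu}. It provides a finite-dimensional, translation-invariant space $\mathcal V$ of exponential polynomials with the following property. For all $C^3$ functions $f,f'$ on the unit tangent bundle of $M$, the correlation
\[
K(t)=\int f\cdot(f'\circ\flow_t)
\]
differs from an element of $\mathcal V$ by $O(e^{-t/4}\|f\|_{C^3}\|f'\|_{C^3})$ for $t\geq0$.

\begin{lem}\label{lem:mixing}
Let $P$ be a block of length $l$ and let $r\geq e^{-l/(16m+32)}$. Every ball of radius $r$ contains $(p_g,q_g,s_g)$ for at most $O(e^{ml}r^{2m+1})$ elements $g\in P$.
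\end{lem}

\begin{proof}
We may assume that $r$ is small. Let $P\subset h^{-1}\Gamma h'$ and let $(p_0,q_0,s_0)$ be the center of the ball. Let $f$ and $f'$ be non-negative bumps of height $1$ about $h\nn^-_{q_0}o$ and $h'\nn^+_{p_0}o$, with radius a large multiple of $r$.

Lifting to $\HH^n$ writes $K(t)$ as a sum of non-negative terms indexed by $g\in h^{-1}\Gamma h'$. The term of $g$ vanishes unless $(p_g,q_g,s_g)=(p_0,q_0,t)+O(r)$. The vectors that stay $r$-close to a given orbit for time $t$ have volume comparable to $r^{2m+1}e^{-mt}$. So each term is $\lesssim r^{2m+1}e^{-mt}$, and it is $\gtrsim r^{2m+1}e^{-mt}$ if $(p_g,q_g,s_g)$ is within $r$ of $(p_0,q_0,t)$.

By Lemma \ref{lem:spacing}, only $O(e^{ml}r^{2m})$ terms occur for $|t-s_0|\leq1$, each during a time $O(r)$. Thus $\int_{s_0-1}^{s_0+1}K\lesssim r^{4m+2}$. On $\mathcal V$, the value at a point is bounded by a constant times the $L^1$ norm over the surrounding interval of length $2$. Hence
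\[
K(s_0)\lesssim r^{4m+2}+e^{-l/4}r^{-6}\lesssim r^{4m+2}.
\]
Dividing by $r^{2m+1}e^{-ms_0}$ gives the claim.
\end{proof}

By Lemma \ref{lem:spacing}, every block is a union of $O(1)$ blocks in which the points $\xi_a=(q_a,p_a)$ are $e^{-l/2}$-separated. In the next three subsections, $P$ is such a \emph{separated} block, $N=e^{ml}$, and $y$ ranges over a ball $Y$ of radius $O(\eps)$ about $0$.

We call $\{\phi_a(y)+s=0\}$ the \emph{sheet} of $a$ and $u_a=\nabla\phi_a$ its \emph{slope}. By \eqref{eq:rankone}, in every $C^j$ norm,
\[
\phi_a(p,q)=s_a-l+\beta(p,q_a)+\beta(q,p_a)+O(e^{-l}),\qquad\beta(p,q)=\log(1-2p\cdot q+|p|^2|q|^2).
\]
This has three consequences. First,
\begin{equation}\label{eq:slopes}
u_a(y)-u_{a'}(y)=-2(\xi_a-\xi_{a'})+O(\eps|\xi_a-\xi_{a'}|).
\end{equation}
Second, for fixed $y$, the jet $(u_a(y),\phi_a(y))$ is a bi-Lipschitz function of $(\xi_a,s_a)$ up to $O(e^{-l})$. So these jets also satisfy the bound of Lemma \ref{lem:mixing}. Third, $\beta(p,q)=2\log\big|p-q/|q|^2\big|+2\log|q|$ for $q\neq0$, and differentiating twice gives
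\begin{equation}\label{eq:hess}
\nabla^2\phi_a=H(u_a)+O(e^{-l}).
\end{equation}
Here, for $u=(u',u'')$ and $z=(z',z'')$ in $\RR^m\times\RR^m$, the quadratic form $H(u)$ is
\[
H(u)[z]=\tfrac12|u'|^2|z'|^2-(u'\cdot z')^2+\tfrac12|u''|^2|z''|^2-(u''\cdot z'')^2.
\]

\subsection{Tangencies}

For a tuple $\mathbf u=(u_1,\dots,u_k)$ of slopes, put
\[
J(\mathbf u)=|(u_2-u_1)\wedge\dots\wedge(u_k-u_1)|\qquad\text{and}\qquad\Theta(\mathbf u)=\min\big(J(\mathbf u'),J(\mathbf u'')\big),
\]
where $\mathbf u'$ and $\mathbf u''$ are the two projections to $\RR^m$. The sheets through a point are transverse exactly when $J\neq0$. For $k\in\{3,4\}$, we say that $\mathbf u$ is \emph{$\rho$-spread} if $\Theta\geq\rho$ on each of its subtuples of size $k-1$. By convention, every pair is $\rho$-spread.

\begin{lem}\label{lem:rank}
Let $k\in\{3,4\}$ and let $\mathbf u$ be a bounded, $\rho$-spread $k$-tuple with $J(\mathbf u)=0$, where $0<\rho\leq1$. Let $V$ be the span of the $u_i-u_1$, and define $t\in\RR^k$ by $\sum t_i=0$, $\sum t_iu_i=0$ and $t_k=1$. Then the restriction of $\calQ=\sum t_iH(u_i)$ to $V^\perp$ has two eigenvalues of modulus $\gtrsim\rho^C$.
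\end{lem}

\begin{proof}
It suffices to show that the rank is at least $2$. Indeed, the second largest modulus of an eigenvalue is then continuous and positive on the compact set of tuples under consideration. Its minimum is a positive semialgebraic function of $\rho$, so it is $\gtrsim\rho^C$ \cite[Section 2.6]{BCR}.

The form $\calQ$ does not change when all the $u_i$ are translated, so let $u_1=0$. If $k=3$, then $u_3=\lambda u_2$ with $\lambda\neq0,1$, and $\calQ=(\lambda^2-\lambda)H(u_2)$. Since $u_2'$ and $u_2''$ are non-zero, $H(u_2)$ is positive definite on $(u_2')^\perp\times(u_2'')^\perp\subset V^\perp$.

Now let $k=4$. The plane $V$ projects isomorphically onto planes $V',V''\subset\RR^m$, which give two Euclidean structures on $V$. Consider the quadratic form $B(\omega)=\sum t_i\,\omega(u_i)^2$ on $V^*$. It is non-zero. Otherwise $\sum t_iF(u_i)=0$ for every quadratic polynomial $F$ on $V$, which fails when $F$ defines the union of the lines $u_1u_2$ and $u_1u_3$.

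The numbers $\lambda'=\frac12\sum t_i|u_i'|^2$ and $\lambda''=\frac12\sum t_i|u_i''|^2$ are half the traces of $B$ for the two Euclidean structures. We have a $\calQ$-orthogonal decomposition
\[
V^\perp=(V')^\perp\oplus(V'')^\perp\oplus\Sigma,\qquad\Sigma=V^\perp\cap(V'\times V'').
\]
The first two summands have dimension $m-2\geq1$, and $\calQ$ equals $\lambda'|z'|^2$ and $\lambda''|z''|^2$ on them. Identify $z\in\Sigma$ with the functional $\omega(u)=u'\cdot z'=-u''\cdot z''$ on $V$. Then
\[
\calQ[z]=\lambda'|z'|^2+\lambda''|z''|^2-2B(\omega)\qquad(z\in\Sigma).
\]
If $\lambda'\lambda''\neq0$, the first two summands give rank at least $2$. Otherwise $B$ is non-zero and traceless, hence indefinite. If exactly one of $\lambda',\lambda''$ is non-zero, then $\calQ$ is non-zero on one of the first two summands and also on $\Sigma$. If both vanish, then $\calQ|_\Sigma=-2B$ has rank $2$.
\end{proof}

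\subsection{Counting intersections}

Let $\calR$ be a translation-invariant set of $k$-tuples of slopes. Define $I_k(\tau,\calR)$ as the sum, over $k$-tuples of distinct elements $a_i\in P$, of the volume of
\[
\big\{(y,s)\in Y\times\RR:\ |\phi_{a_i}(y)+s|\leq\tau\text{ for all }i\ \text{ and }\ (u_{a_i}(y))_i\in\calR\big\}.
\]
By \eqref{eq:slopes}, the derivative of $\phi_a-\phi_{a'}$ in the direction of $\xi_a-\xi_{a'}$ has modulus at least $|\xi_a-\xi_{a'}|$ throughout $Y$. Since $P$ is separated, for all $\tau>0$ and $\lambda\leq1$ we get
\begin{equation}\label{eq:I2}
I_2(\tau,\{J\leq\lambda\})\lesssim\tau^2\sum_{0<|\xi_a-\xi_{a'}|\leq\lambda}|\xi_a-\xi_{a'}|^{-1}\lesssim(N\tau)^2\lambda.
\end{equation}
For $\lambda=1$, this counts all pairs.

\begin{lem}\label{lem:count}
There is a $c_1=c_1(n)>0$ such that if $N^{-1}\leq\tau\leq N^{-1/2}$ and $N^{-c_1}\leq\lambda,\rho\leq1$, then
\begin{align}
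I_k(\tau,\{J\leq\lambda,\ \rho\text{-spread}\})&\lesssim(N\tau)^k\lambda&&(k=2,3,4),\label{eq:countA}\\
I_k(\tau,\{J\geq\lambda,\ \Theta\leq\rho\})&\lesssim(N\tau)^k\rho/\lambda&&(k=2,3).\label{eq:countB}
\end{align}
\end{lem}

\begin{proof}
Let $r=e^{-l/(16m+32)}$ and $\sigma=\sqrt r$, and note that $\tau\leq r$. View $\calR$ as a set of difference vectors $(u_i-u_1)_{i\geq2}$ in a fixed ball, and let $|\calR|_\delta$ be the volume of its $O(\delta)$-neighborhood. For $k\leq4$, the set $\{J\leq\lambda\}$ has volume $O(\lambda^2)$, because $J$ is a product of successive distances to subspaces of codimension at least $4$. Similarly, $\{\Theta\leq\rho\}$ has volume $O(\rho)$ for $k\leq3$.

Consider a ball of radius $\delta\geq r$ in $Y$. If a tuple contributes over this ball, then at the center the values $\phi_{a_i}$ agree up to $O(\delta)$ and the slopes are within $O(\delta)$ of $\calR$. Choose $a_1$ freely and apply Lemma \ref{lem:mixing} to the other jets. The number of contributing tuples is
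\begin{equation}\label{eq:tuples}
O\big(N^k\delta^{k-1}|\calR|_\delta\big).
\end{equation}

\emph{Transverse tuples.} Suppose that $J\geq\lambda'\geq\sigma$ on $\calR$, and cover $Y$ by $O(r^{-2m})$ balls of radius $r$. For a contributing tuple, the differential of $(\phi_{a_i}-\phi_{a_1})_{i\geq2}$ varies by $O(r)$ on the ball, while its least singular value is $\gtrsim\sigma$. So this map is injective, with Jacobian $\gtrsim\lambda'$, on each member of a family of parallel $(k-1)$-dimensional slices. The tuple thus contributes $O(\tau^kr^{2m-k+1}/\lambda')$. By \eqref{eq:tuples},
\[
I_k(\tau,\calR)\lesssim(N\tau)^k|\calR|_r/\lambda'.
\]
This proves \eqref{eq:countB}. Summing over dyadic ranges of $J$, it also bounds the part of \eqref{eq:countA} where $J\geq\sigma$.

\emph{Nearly tangent tuples.} In view of \eqref{eq:I2}, it remains to treat $k\in\{3,4\}$ and $\calR=\{J\leq\sigma,\ \rho\text{-spread}\}$. We take $c_1$ so small that $\sigma$ is much less than each power of $\rho$ that occurs below. Cover $Y$ by $O(\sigma^{-2m})$ balls of radius $\sigma$. By \eqref{eq:tuples}, each has $O(N^k\sigma^{k+1})$ contributing tuples.

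Fix a ball, a tuple, and a point where it contributes. Moving the last slope by at most $\sigma/\rho$ gives a $(\rho/2)$-spread tuple with $J=0$. Let $V$, $t$ and $\calQ$ be as in Lemma \ref{lem:rank}, and let $\Sigma_0\subset V^\perp$ be spanned by the two eigenvectors provided there. Put
\[
F=(\phi_{a_i}-\phi_{a_1})_{2\leq i<k}\qquad\text{and}\qquad f=\sum t_i\phi_{a_i}.
\]
The set to be measured satisfies $|F|\lesssim\tau$ and $|f|\lesssim\tau/\rho$. On the ball, $|\nabla f|\lesssim\sigma\rho^{-C}$, and $\nabla^2f=\calQ+O(\sigma\rho^{-C})$ by \eqref{eq:hess}.

The singular values of $dF$ are $\gtrsim\rho$. We can therefore use $F$, the projection to $\Sigma_0$, and $2m-k$ further linear coordinates along $V^\perp$ as coordinates near the ball. The inverse chart has first and second derivatives $O(\rho^{-C})$. Fix all coordinates except those of $\Sigma_0$. Because $\nabla f$ is small, $f$ becomes a function on a disk with Hessian $\calQ|_{\Sigma_0}+O(\sigma\rho^{-C})$. Its gradient is then a bi-Lipschitz map with constant $O(\rho^{-C})$.

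On this disk, the region $|\nabla f|\leq\sqrt\tau$ has area $O(\tau\rho^{-C})$. For dyadic $\delta\geq\sqrt\tau$, the region $|\nabla f|\asymp\delta$ is covered by $O(\rho^{-C})$ disks of radius at most $\delta$, on each of which one directional derivative of $f$ is $\gtrsim\delta$. Hence $\{|f|\lesssim\tau/\rho\}$ has area $O(\tau\rho^{-C}\log N)$. Integrating over $s$, $F$ and the remaining coordinates, the tuple contributes $O(\tau^k\sigma^{2m-k}\rho^{-C}\log N)$. In total,
\[
I_k(\tau,\calR)\lesssim(N\tau)^k\sigma\rho^{-C}\log N\lesssim(N\tau)^kN^{-c_1}
\]
if $c_1$ is small enough.
\end{proof}

\subsection{The fourth moment}

\begin{proof}[Proof of Proposition \ref{prop:short}]
We may assume that $P$ is separated. We have $N=\mu T$. By Fourier inversion, each term in the expansion of $|X|^2$ or $|X|^4$ is a superposition of oscillating functions with phases $T\sum t_i(\phi_{a_i}(y)+s)$. Here we have combined the coefficients of repeated elements, so that the $a_i$ are distinct. If there are at least two of them and some $|t_i|\geq1/2$, then the gradient of the phase in $(y,s)$ has norm
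\begin{equation}\label{eq:gradient}
\gtrsim T\,J\big((u_{a_i}(y))_i\big).
\end{equation}

For a pair $a\neq a'$, we have $J\geq N^{-1/(2m)}\geq T^{-1/4}$. So the off-diagonal terms of $\int|X|^2$ are negligible by integration by parts. The diagonal terms give $O(N/T)=O(\mu)$, which is the first claim.

For the second claim, put
\[
\tau_0=\mu^3/T,\qquad\lambda=\mu^{-2},\qquad\rho=\mu^{-28}.
\]
Choose $\eta_0$ so small that $\rho\geq N^{-c_1}$ and $3\tau_0\leq N^{-1/2}$, and that $\tau_0$ is much less than $\rho$. Take $Y$ large enough that the support of $X$ lies well inside $Y\times\RR$.

Call a point of $Y\times\RR$ \emph{bad} if, among the $a$ with $|\phi_a(y)+s|\leq3\tau_0$, some pair or triple has $\Theta\leq2\rho$. If no pair does, then every triple is $\rho$-spread. Splitting according to whether $J\leq\sqrt\rho$, Lemma \ref{lem:count} shows that the bad set has volume
\[
O\big((N\tau_0)^3\sqrt\rho\big)=O(\mu^{-2}).
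\]
Mollify the indicator function of its complement at scale $\tau_0$. This gives a function $\chi$ with values in $[0,1]$ such that $\int(1-\chi)\lesssim\mu^{-2}$ and $|\partial^\nu\chi|\lesssim\tau_0^{-|\nu|}$. Every point where $\chi\neq0$ is within $\tau_0$ of a point that is not bad. At such a point, any three or four sheets with $|\phi_a+s|\leq\tau_0$ have $\rho$-spread slopes.

We claim that
\begin{equation}\label{eq:fourth}
\int\chi|X|^4\lesssim\mu^2.
\end{equation}
Expand the fourth power, and let $k$ be the number of distinct elements in a term. By the decay of $\psi$, the integrand is $O(2^{-10j})$ where $\max_i|\phi_{a_i}+s|\geq2^j/T$. With \eqref{eq:I2}, this shows that the terms with $k\leq2$ contribute $O(\mu^2)$.

For $k\in\{3,4\}$, split each term with a smooth cutoff in $J^2/\lambda^2$, where $J$ refers to the $k$ distinct slopes. On the part where $J\geq\lambda$, the bound \eqref{eq:gradient} applies, since some element occurs only once. Each integration by parts then gains a factor $(T\lambda\tau_0)^{-1}=\mu^{-1}$, so this part is negligible. On the part where $J\leq2\lambda$, the region $\max_i|\phi_{a_i}+s|>\tau_0$ is negligible, and on the rest the slopes are $\rho$-spread. By \eqref{eq:countA}, the total contribution of this part is
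\[
\lesssim\sum_{j\geq0}2^{-10j}(2^j\mu)^k\lambda\lesssim\mu^2.
\]
This proves \eqref{eq:fourth}. Finally, by H\"older's inequality,
\[
\int_A|X|\leq|A|^{3/4}\Big(\int\chi|X|^4\Big)^{1/4}+\Big(\int(1-\chi)\Big)^{1/2}\|X\|_2\lesssim\mu^{1/2}|A|^{3/4}+\mu^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Long arcs}

For the last proposition, we remove an arc of length $\log T$ from each end of $b$ and apply \eqref{eq:I2} to what is left.

\begin{proof}[Proof of Proposition \ref{prop:long}]
Let $P\subset h^{-1}\Gamma h'$. Group the cubes into columns according to their projection to the $(p,q)$ variables, and consider a column with center $(p_0,q_0)$ that contains some $b\in P$. By cocompactness, there are $h_1,h_2$ in a fixed finite set and $k_1,k_2\in G$ within $\eps$ of the identity such that
\[
g_1=\nn^-_{q_0}d_{\log T}\,k_1\in h^{-1}\Gamma h_1\qquad\text{and}\qquad g_2=k_2\,d_{\log T}\nn^+_{-p_0}\in h_2^{-1}\Gamma h'.
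\]
Both lie in $\calB_{O(\eps)}(\log T)$, with $q_{g_1}=q_0+O(1/T)$ and $p_{g_2}=p_0+O(1/T)$. So $(g_1,g_2)$ determines the column up to $O(1)$ choices. Attach the point $y=(p_{g_1},q_{g_2})$ to the column. By Lemma \ref{lem:spacing}, a ball of radius $1/T$ contains the points attached to only $O(1)$ columns.

For $b$ in the column, the element $a=g_1^{-1}bg_2^{-1}$ lies in $h_1^{-1}\Gamma h_2\cap\calB_{O(\eps)}(l-2\log T)$. These finitely many sets split into $O(1)$ separated blocks, with $O(\eps)$ in place of $\eps$ and $N'$ in place of $N$. By \eqref{eq:coords},
\[
e^{s_b}=\langle ag_2e_\infty,g_1^{-1}e_0\rangle=e^{s_{g_1}+s_{g_2}}\langle a\,w(q_{g_2}),v(p_{g_1})\rangle.
\]
Thus $s_b-\phi_a(y)$ is constant in the column.

If $Z_0$ is large, a cube with $Z(Q)>Z_0$ therefore yields $\gtrsim Z(Q)^2$ pairs $a\neq a'$ in a common separated block with $|\phi_a(y)-\phi_{a'}(y)|\leq1/T$. Thicken each point $(y,-\phi_a(y))$ to a ball of radius $1/T$. Summing over the separated blocks and using \eqref{eq:I2}, we find that
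\[
\sum_{Z(Q)>Z_0}Z(Q)^2\lesssim T^{2m+1}\sum I_2(4/T,\{J\leq1\})\lesssim T^{2m-1}N'^2.\qedhere
\]
\end{proof}

Theorem \ref{thm:all} is now proved.

\section{An arithmetic example}

It remains to show that the exponent cannot be less than $n-2$.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Consider the form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$. Let $\Gamma$ be the group of its automorphisms over $\ZZ[\sqrt2]$ that preserve the future cone and are congruent to the identity modulo $6n$. This is a standard torsion-free cocompact lattice. Let $M=\Gamma\backslash\HH^n$.

The Galois conjugate $\overline\gamma$ of $\gamma\in\Gamma$ preserves a positive definite form, so $|\tr\overline\gamma|\leq n+1$. If $\gamma\neq1$, then its eigenvalues other than $e^{\ell(\gamma)}$ have modulus at most $1$, so $|\tr\gamma-e^{\ell(\gamma)}|\leq n$. Also,
\[
\tr\gamma+\tr\overline\gamma\in2(n+1)+6n\ZZ.
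\]
Every number $e^{\ell(\gamma)}$ is therefore within $2n+1$ of this arithmetic progression. So there are arbitrarily large $x$ such that $[x,x+1]$ contains no $e^{\ell(\gamma)}$. On such an interval the counting function is constant, whereas the main term increases by at least $x^{n-2}$. Hence
\[
\max\big(|E_M(x)|,|E_M(x+1)|\big)\geq\tfrac12x^{n-2}.\qedhere
\]
\end{proof}

\end{document}
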